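# Expansion of odd powers of the infinite product $(1-x)(1-x^2)(1-x^3)\cdots$ into triple series, and the density of their terms

Claude

*Autonomous unpublished manuscript*

**§1.** Put $s=(1-x)(1-x^2)(1-x^3)\cdots$ and $s^r=\sum p_r(m)x^m$. With $x=e^{2\pi i\tau}$ and $\eta=x^{1/24}s$, Euler's expansion of $s$ into a simple series (E541) reads
$$\eta=\sum_{a\equiv1\ (4)}\Big(\frac a3\Big)x^{a^2/24}.\tag{1}$$
Thus $s$ is *lacunary*: its nonzero coefficients have density zero. We ask what replaces (1) for higher odd powers, and whether any of them is lacunary. For every $r\equiv5,7,11,13\pmod{24}$ we shall find a triple series (§15). For these exponents, and for every odd multiple of 3 greater than 3, we shall prove that a positive proportion of the coefficients are nonzero (§23).

**§2.** Jacobi's identity shows that $s^3$ is lacunary. Serre (Glasgow Math. J. 27, 1985) proved that for even $r>0$ the power $s^r$ is lacunary exactly when $r=2,4,6,8,10,14,26$. As far as I know, the question has not been decided for any odd $r\ge5$; see Ono, *The Web of Modularity*, Problem 3.51, and Heim, Neuhauser and Weisse (arXiv:1808.00431).

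The general nonvanishing theorems of Ono and Skinner (Invent. Math. 134, 1998) and Ono (J. reine angew. Math. 533, 2001) miss positive density by a power of a logarithm. Modulo a prime, Bellaïche, Green and Soundararajan (arXiv:1704.07440) obtain $\gg\sqrt X/\log\log X$ nonzero coefficients up to $X$. The recent work on Goldfeld's conjecture by Smith, by OpenAI (preprint, September 2026) and by Burungale and Tian (arXiv:2611.11566) concerns elliptic curves, and hence weight $3/2$.

The idea of getting positive density from a congruence modulo 3 and a count of cubic fields is due to James (J. Amer. Math. Soc. 11, 1998), Vatsal (Duke Math. J. 98, 1999) and Kohnen (J. reine angew. Math. 508, 1999). The coding in §6 is Linnik's, as presented by Ellenberg, Michel and Venkatesh (arXiv:1001.0897). The descent by two Hecke operators is modelled on that of Nicolas and Serre for integral weight modulo 2 (C. R. Math. 350, 2012).

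**§3.** Fix $k\in\{5,7,11,13\}$, and take $\delta$ from the table below. Let $\chi(t)=(t,-\delta k)_2$ be the 2-adic Hilbert symbol, and put $\alpha=\chi(2)$, $\beta=\chi(3)$, $\kappa=-\chi(-1)$. The last column is for use in §8.

| $k$ | $\delta$ | $\alpha$ | $\beta$ | $\kappa$ | $(a^*,b^*)$ |
|---|---|---|---|---|---|
| 5 | 1 | $-1$ | $-1$ | $+1$ | $(1,0)$ |
| 7 | 2 | $+1$ | $-1$ | $-1$ | $(2,0)$ |
| 11 | 1 | $-1$ | $+1$ | $-1$ | $(1,0)$ |
| 13 | 2 | $-1$ | $+1$ | $+1$ | $(2,1)$ |

Regard vectors $v=(v_1,v_2,v_3)$ as pure Hamilton quaternions, and write $|v|^2=v\cdot v$. An invertible quaternion $g$, of norm $\mathrm Ng$, acts as the rotation $g(v)=gvg^{-1}$. Let $G=SO_3(\mathbb Z)\cong S_4$. Its subgroup $G^+\cong A_4$ comes from the Hurwitz units. The other elements, among them $\iota(v)=(-v_2,-v_1,-v_3)$, come from quaternions of norm 2.

On $E=\{v\in\mathbb Z_2^3:|v|^2\in\delta k(1+8\mathbb Z_2)\}$ choose a function $\varepsilon=\pm1$ satisfying
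$$\varepsilon(u\,g(v))=\chi(u\,\mathrm Ng)\,\varepsilon(v)\tag{2}$$
for all $u\in1+4\mathbb Z_2$ and all 2-adic quaternions $g\neq0$. It exists and is unique up to sign. Indeed, the action on $E$ is transitive, and a stabilizer has $u=1$ and $g\in\mathbb Q_2(v)$, so that $\chi(\mathrm Ng)=1$. Put $\varepsilon=0$ outside $E$.

A pure $g\ne0$ orthogonal to $v\in E$ sends $v$ to $-v$. Also $(g^2,v^2)_2=-1$, since the 2-adic quaternions form a division algebra. Hence $\varepsilon(-v)=\kappa\varepsilon(v)$.

**§4.** Put
$$\Lambda=\{v\in\mathbb Z^3:\delta\text{ divides }|v|^2\},\qquad L=\{w:w\cdot\Lambda\subset4\delta\mathbb Z\}.$$
Then $L=4\mathbb Z^3$ if $\delta=1$, and $L=8\mathbb Z^3+\mathbb Z(4,4,4)$ if $\delta=2$. The completions $\Lambda_2$ and $L_2$ are stable under all 2-adic rotations, because a sum of three squares divisible by 4 has even terms.

Let $v\in E$ and $w\in L_2$. Then $|v+w|^2=u^2|v|^2$ with $u\in1+4\mathbb Z_2$. The quaternion $g=v+w+uv$ takes $uv$ to $v+w$, and $\mathrm Ng=4u|v|^2\mu$, where
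$$\mu=\Big(\frac{1+u}2\Big)^2-\frac{|w|^2}{4|v|^2}.$$
If $\delta=1$, then $\mu\equiv1\pmod4$. If $\delta=2$, then $\mu\equiv1$ or $1+2k\pmod8$. In either case $\chi(\mu)=1=\chi(|v|^2)$. So $\varepsilon$ is a function on $\Lambda/L$.

Every function on $\Lambda/L$ obeying (2) is a multiple of $\varepsilon$. To see this, note first that it vanishes on $2\Lambda_2$. Each such class is fixed by a quarter-turn if $\delta=1$, and by $u=5$ if $\delta=2$, and these carry the sign $-1$. At any other point $v$ of its support, $\chi$ must be trivial on the norms from $\mathbb Q_2(v)$. Hence $|v|^2/(\delta k)$ is a square, which forces $v\in E$.

**§5.** Put $\varphi(v)=1$ if $v$ is congruent modulo 3 to a cyclic permutation of $(-1,1,0)$, put $\varphi(v)=-1$ if $-v$ is, and put $\varphi(v)=0$ otherwise. Up to a factor, this is the only alternating function on $\mathbb F_3^3$.

Let $l\ge0$ be even and $d=(k-3)/2+l$, so that $(-1)^d=-\kappa$. Let $H_d$ be the space of rational homogeneous harmonic polynomials of degree $d$. For $P\in H_d$ form
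$$\theta_P=\sum_{v\in\Lambda}\varepsilon(v)\varphi(v)P(v)\,x^{|v|^2/(24\delta)}.$$
All exponents lie in $k/24+\mathbb Z_{\ge0}$.

The finite Fourier transform on $\Lambda/3L=\Lambda/L\times\mathbb F_3^3$, for the pairing $v\cdot w/(12\delta)$, preserves both the rule (2) and alternation. It therefore takes $\varepsilon\varphi$ to a multiple of itself. By Poisson summation, $F=\theta_P/\eta^k$ satisfies $F(-1/\tau)=c\,\tau^lF(\tau)$ for a constant $c$. Moreover $F$ has period 1 and is holomorphic, including at infinity. If $F\ne0$, the relations of the modular group give $c^2=c^3=1$. Thus
$$\theta_P\in\eta^kM_l,\tag{3}$$
where $M_l$ denotes the modular forms of weight $l$ on $SL_2(\mathbb Z)$ with rational coefficients. To show that every element of $\eta^kM_l$ arises, we study these sums 3-adically.

**§6.** Identify the quaternions over $\mathbb Z_3$ with the $2\times2$ matrices, so that the coordinate vectors $e_1,e_2,e_3$ reduce modulo 3 to
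$$\begin{pmatrix}1&1\\1&-1\end{pmatrix},\qquad\begin{pmatrix}-1&1\\1&1\end{pmatrix},\qquad\begin{pmatrix}0&-1\\1&0\end{pmatrix}.$$
Call
$$A=(1,1,1),\quad B=(1,-1,-1),\quad C=(-1,1,-1),\quad D=(-1,-1,1)$$
the *letters*. The group $G$ permutes them up to sign. A letter $\pi$ acts as the half-turn $\pi(v)=\frac23(v\cdot\pi)\pi-v$, and its matrix is integrally conjugate to $\left(\begin{smallmatrix}0&1\\-3&0\end{smallmatrix}\right)$.

Modulo 3 the images of these four matrices are the four points of $\mathbb P^1(\mathbb F_3)$. So each line $\xi\in\mathbb P^1(\mathbb Z_3)$ has a letter. The matrix $\pi$ exchanges the lines of letter $\pi$ with all the others, and triples distances among the former. Let $\pi_1$ be the letter of $\xi$, let $\pi_2$ be that of $\pi_1\xi$, and continue. The classes of $\xi$ modulo $3^m$ then correspond bijectively to the words $\pi_1\cdots\pi_m$ with no two neighbours equal.

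A point of $\Omega=\{v\in\mathbb Z_3^3:|v|^2=-1\}$ amounts to a pair of lines $\xi_\pm$, distinct modulo 3, on which it has the eigenvalues $\pm1$. Write $\pi_1,\pi_2,\dots$ for the letters of $\xi_+$ and $\pi_0,\pi_{-1},\dots$ for those of $\xi_-$. This identifies $\Omega$ with the doubly infinite words with no two neighbours equal. The map $\sigma v=\pi_1(v)$ shifts the word, and $v\mapsto-v$ reverses it. Put
$$t_i=\det(\pi_{i-1},\pi_i,\pi_{i+1})\bmod3.$$
Given two neighbours, the three choices of the next letter give the three values of $t_i$. Since $G^+$ is simply transitive on the pairs $(\pi_0,\pi_1)$, the $t_i$ identify $G^+\backslash\Omega$ with $\mathbb F_3^{\mathbb Z}$. We have
$$t_i(\iota v)=-t_i(v),\qquad t_i(\sigma v)=t_{i+1}(v),\qquad t_i(-v)=-t_{1-i}(v).\tag{4}$$

**§7.** A fundamental domain for $G^+$ is given by $(\pi_0,\pi_1)=(D,A)$, that is, by $v\equiv(-1,1,0)\pmod3$. On it $\xi_+=(1:3y)$ and $\xi_-=(3z:1)$, with arbitrary $y,z\in\mathbb Z_3$. Note also that $\varphi(v)=1$ exactly when $\pi_1=A$.

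By Mahler's theorem, a continuous $\mathbb F_3$-valued function of several 3-adic integers is uniquely a finite combination of products $\binom ya\binom zb\cdots$. Its *degree* is the largest $a+b+\cdots$ that occurs. A $\mathbb Z_3$-valued polynomial reduces to a function of no larger degree. Degrees at most add in products, and taking a difference lowers the degree.

Write $y=\sum y_j3^j$ in digits. For $m\ge1$ the product $\pi_1\cdots\pi_m$ depends only on $c=y\bmod3^{m-1}$. It has determinant $3^m$ and image $\xi_++3^m\mathbb Z_3^2$. So it equals $\left(\begin{smallmatrix}1&0\\3c&3^m\end{smallmatrix}\right)h$ with $h\in SL_2(\mathbb Z_3)$.

Modulo 3, $h$ permutes the four points evenly. It takes $\pi_{m-1},\pi_m,\pi_{m+1}$ to $(1:y'),(0:1),(1:y_{m-1})$, where $y'$ depends only on $c$. Translations are also even permutations, so $t_m=\pm(y_{m-1}-y')$ with a constant sign. The same argument relates $t_{1-m}$ to $z$. For integers $a,b\ge0$ with ternary digits $a_j,b_j$, Lucas's congruence now gives
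$$[a,b]:=\prod_{j\ge0}t_{j+1}^{a_j}\,t_{-j}^{b_j}=\pm\binom ya\binom zb+\text{terms of lower degree}.\tag{5}$$
These monomials form a basis of the continuous functions $G^+\backslash\Omega\to\mathbb F_3$.

**§8.** For positive $n\equiv k\pmod{24}$ let $S_n=\{v\in\mathbb Z^3:|v|^2=\delta n\}$. For $v\in S_n$ put $\hat v=v/\sqrt{-\delta n}\in\Omega$, taking the root congruent to 1 modulo 3. To a continuous function $f$ on $G^+\backslash\Omega$, with values in $\mathbb F_3$, $\mathbb Z_3$ or $\mathbb Q_3$, attach
$$\Theta(f)=\sum_nc_n(f)\,x^{n/24},\qquad c_n(f)=\sum_{v\in G^+\backslash S_n}\varepsilon(v)f(\hat v).$$
Write $f\sim f'$ if $f-f'$ is a sum of functions of the forms
$$F(\iota v)-\alpha F(v),\qquad F(\sigma v)-\beta F(v),\qquad F(-v)-\kappa F(v).$$
The three substitutions permute $S_n$ and multiply $\varepsilon$ by $\alpha,\beta,\kappa$. So equivalent functions have the same series.

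By (4), $[a,b]\sim0$ unless $(-1)^{a+b}=\alpha$. In that case
$$[a,b]\sim\alpha\kappa\,[b,a].$$
Moreover $[3a+e,b]\sim\beta\,[a,3b+e]$ for $e=0,1,2$ and all $a,b$.

Suppose $a\ge b$ and $(-1)^{a+b}=\alpha$. If $\lfloor a/3\rfloor>b$, the last relation lowers the degree. If $a=b$, then $k=7$ and $\alpha\kappa=-1$, so $[a,b]\sim0$. If $\lfloor a/3\rfloor=b$, then $[a,b]\sim\alpha\beta\kappa[a,b]$, so $[a,b]\sim0$ when $k=13$. The pairs not removed by these rules are exactly
$$(a,b)=(a^*,b^*)+i\,(1,1)+j\,(3,1),\qquad i,j\ge0.$$
Call these monomials *reduced*, and denote them by $\langle i,j\rangle$. Every $\mathbb F_3$-valued function is equivalent to a combination of reduced monomials of no larger degree. A monomial with $a\ge b$ that is not reduced is equivalent to zero or to a combination of smaller degree.

**§9.** Define $T_pf(v)=\sum_gf(g(v))$ for $p=5,7$, where $g=1+3X$. For $p=5$ let $X$ run through the six vectors $\pm e_i$, so that $\mathrm Ng=10$. For $p=7$ let it run through the eight vectors $(\pm1,\pm1,\pm1)$, so that $\mathrm Ng=28$. Both sets are stable under $G$.

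Split the quaternions at $p$. The lattices $g\mathbb Z_p^2$ are then the $p+1$ sublattices of index $p$. For if two coincided, the rotation $g^{-1}g'$ would lie in $G$ and be trivial modulo 3, so that $g=g'$.

Let $p^*=-5$ or $7$. For $v\in S_n$ the vector $v'=p^*g(v)$ lies in $S_{p^2n}$. It has $\hat v'=g(\hat v)$, and $\varepsilon(v')/\varepsilon(v)$ is a constant sign. A given $v'$ arises once for each sublattice of index $p$ stable under $v'/p$. The number of these is $1$, $1+\big(\frac{-\delta n}p\big)$ or $1+p$, according as $p$ divides $v'$ not at all, exactly once, or at least twice. We obtain Eichler's commutation relation
$$c_n(T_pf)=\pm c_{p^2n}(f)\pm\Big(\frac{-\delta n}p\Big)c_n(f)\pm p\,c_{n/p^2}(f),\tag{6}$$
with signs depending only on $p$ and $k$. By this formula we let $T_p$ act on the series themselves.

**§10.** We next find the leading terms of $U=T_5$ and $V=T_7-T_5+1$ modulo 3. Viewing $X$ as a matrix, $1+3X$ sends
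$$y\mapsto\frac{y+X_{21}-3X_{11}y}{1+3X_{11}+9X_{12}y}=y+X_{21}+\sum_{j\ge2}3^{j-1}R_j,$$
where $R_j$ is an integral polynomial of degree $j$ in $(X,y)$. Likewise $z\mapsto z+X_{12}+\cdots$.

Let $\partial_y,\partial_z$ be the forward differences. In characteristic 3, translating $y$ by $3^{j-1}R_j$ acts as
$$\sum_m\binom{R_j}m\partial_y^{3^{j-1}m}.$$
Since $3^{j-1}>j$, every term with $m>0$ loses degree. So if $f$ has degree $e$, then $f(g(v))$ differs from $f(y+X_{21},z+X_{12})$ by a function of $(X,y,z)$ of degree less than $e$.

Let $\nabla_i$ be the central second difference in $X$ in the direction $e_i$. The sums defining $T_5$ and $T_7$ are $6+\sum\nabla_i$ and $\prod(2+\nabla_i)$, evaluated at $X=0$. Hence $U$ and $V$ are given by
$$\sum_i\nabla_i\qquad\text{and}\qquad2\sum_{i<j}\nabla_i\nabla_j+\nabla_1\nabla_2\nabla_3.$$
By the matrices of §6, the leading terms of $\nabla_1,\nabla_2,\nabla_3$ are $(\partial_y+\partial_z)^2$, $(\partial_y+\partial_z)^2$, $(\partial_y-\partial_z)^2$. Those of $U$ and $V$ are therefore $-\partial_y\partial_z$ and $-\partial_y\partial_z(\partial_y+\partial_z)^2$. By (5),
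$$U[a,b]=\pm[a-1,b-1]+\cdots,$$
$$V[a,b]=\pm[a-3,b-1]\pm[a-2,b-2]\pm[a-1,b-3]+\cdots.$$
The omitted terms have degree less than $a+b-2$ and $a+b-4$ respectively. A symbol with a negative entry is zero.

**§11.** Combine this with §8. Up to equivalence and terms of lower degree,
$$U\langle i,j\rangle=\pm\langle i-1,j\rangle\ \ (i\ge1),\qquad U\langle0,j\rangle=0,\qquad V\langle0,j\rangle=\pm\langle0,j-1\rangle\ \ (j\ge1).$$
Let $f$ be a nonzero combination of reduced monomials. If some term of highest degree has $i\ge1$, apply $U$. Otherwise the highest part is a multiple of a single $\langle0,j\rangle$, and if $j\ge1$ we apply $V$. In either case we reach a nonzero combination of reduced monomials of smaller degree. Repeating this, we find that whenever $f\not\sim0$ modulo 3, some product $W$ of the operators $U,V$ satisfies
$$W\,\Theta(f)=\pm\Theta(\langle0,0\rangle).\tag{7}$$

**§12.** The right side of (7) is not zero, as its first coefficient shows. On the fundamental domain, $t_1=0$ means $\sigma v\equiv-v\pmod 3$, that is, $9\mid v\cdot A$. Similarly $t_0=0$ means $9\mid v\cdot D$. The map $\iota$ pairs off the points of $S_k$ in this domain, and paired points contribute equally. The table lists one point of each pair.

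| $k$ | $\langle0,0\rangle$ | points |
|---|---|---|
| 5 | $t_1$ | $(2,1,0)$ |
| 7 | $t_1^2$ | $(2,1,3),\ (2,1,-3)$ |
| 11 | $t_1$ | $(-1,1,3)$ |
| 13 | $t_0t_1^2$ | $(5,1,0),\ (-1,4,3),\ (-1,4,-3)$ |

In each row exactly the first point contributes. Thus $c_k(\langle0,0\rangle)=\pm2$.

It follows that, modulo 3, $\Theta(f)=0$ only if $f\sim0$. So if $f$ is $\mathbb Z_3$-valued and 3 divides $\Theta(f)$, then $f\sim3f'$ with $f'$ again $\mathbb Z_3$-valued. Repetition gives two facts about a continuous $\mathbb Q_3$-valued $f$:

(i) If $\Theta(f)$ has coefficients in $\mathbb Z_3$, it is the series of a $\mathbb Z_3$-valued function.

(ii) If $\Theta(f)=0$, then $f$ is equivalent to functions of arbitrarily small supremum norm.

**§13.** Return now to $\theta_P$. Let rational rotations act on $H_d$ by $g\cdot P=\chi(\mathrm Ng)\,P\circ g^{-1}$. Let $G_A\subset G$ be the stabilizer of $\{\pm A\}$. For $P$ fixed by $G_A$, put $P_\pi=\rho\cdot P$, where $\rho\in G$ takes $A$ to $\pm\pi$. Then put $f_P(v)=P_{\pi_1}(v)$ on $\Omega$.

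The vectors $v$ and $-v$ contribute equally to $\theta_P$, and each $G^+$-orbit has three points with $\pi_1=A$. Therefore
$$\theta_P=6\sum_n\big(\sqrt{-\delta n}\big)^d\,c_n(f_P)\,x^{n/24}.\tag{8}$$

Let $\mathcal P_d$ consist of the $P$ fixed by $G_A$ with $A\cdot P=-P$. For these,
$$f_P(\iota v)=\alpha f_P(v),\qquad f_P(-v)=\beta\kappa\,f_P(\sigma^{-1}v).\tag{9}$$
Suppose that $P\in\mathcal P_d$ and $\theta_P=0$. If $\sigma^mv=v$ with $m$ even, put $\lambda_v(f)=\sum_{i=0}^{m-1}\beta^if(\sigma^iv)$. The continuous functional
$$\lambda_v+\alpha\lambda_{\iota v}+\kappa\lambda_{-v}+\alpha\kappa\lambda_{-\iota v}$$
vanishes on functions equivalent to zero. By (8) and (ii) it vanishes on $f_P$, while by (9) its value there is $4\lambda_v(f_P)$. Hence $\lambda_v(f_P)=0$.

**§14.** From this we determine $P$, by an argument familiar from the study of Margulis invariants of affine groups. By §7, no nonempty word without equal neighbours is a scalar. So the four half-turns generate a free product of four groups of order 2. This acts affinely on $H_d$ by $\pi*Q=\pi\cdot Q+P_\pi$. Write $g*Q=g\cdot Q+P_g$.

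Let $g=\pi_1\cdots\pi_m$ be cyclically reduced, of positive even length. The point $v\in\Omega$ with this periodic word lies on the axis of $g$, and
$$P_g(v)=\sum_{i=1}^m\big((\pi_1\cdots\pi_{i-1})\cdot P_{\pi_i}\big)(v)=\lambda_v(f_P)=0.$$
Since $P_{hgh^{-1}}=h\cdot P_g+(1-hgh^{-1})\cdot P_h$, the polynomial $P_g$ vanishes on the axis of $g$ for every even word $g\ne1$.

Take the Zariski closure of the pairs $(P_g,g)$, for even words $g$, in $H_d\rtimes SO_3$ over $\mathbb C$. It maps onto $SO_3$, since the even words form a nonabelian free group. It is a proper subgroup, since it satisfies $Q(w_g)=0$, where $w_g$ is the axial vector of the skew matrix $g-g^{-1}$. As $H_d$ is irreducible, the closure meets $H_d$ trivially. It is therefore reductive and has a fixed point $Q$ in the affine space.

This point is unique because $d\ge1$, and so it is rational. The letters, acting by $*$, and $G$, acting linearly, normalize the action of the even words. Hence they too fix $Q$. We conclude that $P=Q-A\cdot Q$, with $Q$ in the space $\mathcal Q_d$ of elements of $H_d$ fixed by $G$.

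**§15.** The series $\theta_P$ with $P\in\mathcal P_d$ thus span a space of dimension at least $\dim\mathcal P_d-\dim\mathcal Q_d$. Taking into account the parity of $d$, the two spaces consist of the harmonic relative invariants of the symmetry groups of a hexagonal prism and of a cube. These are reflection groups with degrees $2,2,6$ and $2,4,6$.

Relative invariants of a real reflection group form a free module of rank one over the invariants. The degree of the generator is the number of reflections acting by $-1$ (Stanley, J. Algebra 49, 1977). Restriction to harmonic polynomials removes one degree 2. Hence
$$\sum_d\dim\mathcal P_d\,t^d=\frac{t^c}{(1-t^2)(1-t^6)},\qquad\sum_d\dim\mathcal Q_d\,t^d=\frac{t^e}{(1-t^4)(1-t^6)},$$
the sums being over all $d\ge0$ with $(-1)^d=-\kappa$.

For the prism, one reflection acts by $\beta\kappa$, three by $-\alpha\kappa$ and three by $\alpha\beta\kappa$. For the cube, three act by $-\kappa$ and six by $-\alpha\kappa$. For $k=5,7,11,13$ this gives
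$$(c,e)=(1,3),\ (0,0),\ (4,6),\ (3,3).$$
In each case $t^c(1+t^2)-t^e=t^{(k-3)/2}$. Since $\sum\dim M_l\,t^l=1/((1-t^4)(1-t^6))$, the series $\theta_P$ fill the whole space in (3). That space contains $\eta^r$ when $r\equiv k\pmod{24}$ and $l=(r-k)/2$. We have found the expansion we sought.

*For every positive $r\equiv5,7,11,13\pmod{24}$ there is a rational homogeneous harmonic polynomial $P$ of degree $(r-3)/2$ such that*
$$\prod_{m\ge1}(1-x^m)^r=\sum_{v\in\mathbb Z^3}\varepsilon(v)\varphi(v)P(v)\,x^{(|v|^2-\delta r)/(24\delta)}.$$
*Here $\delta$, $\varepsilon$ and $\varphi$ depend only on $r$ modulo 24.*

For example, if $r=5$ and $\varepsilon(2,1,0)=1$, then $P=(v_1+v_2+v_3)/36$. For $r=5,7,11,13$ themselves, triple series also follow by multiplying classical identities of Euler, Jacobi and Macdonald. The point here is that three variables and one system of signs serve an entire residue class.

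**§16.** Apply (8) and (i) to $\theta_P=6\eta^r$. Since $\sqrt{-\delta n}\equiv1\pmod3$, each such $\eta^r$ is modulo 3 the series of an $\mathbb F_3$-valued function. So is every element of $\eta^k\mathbb F_3[\eta^{24}]$.

Take in particular $\theta_P=6\eta^k$. The rotations of §9 preserve $\pi_1$, so $T_pf_P=f_{P'}$ with $P'=\sum_gP\circ g$. By (3) with $l=0$, the series $\theta_{P'}$ is a multiple of $\theta_P$. Therefore $\eta^k$ is an eigenvector of $U$ and $V$ modulo 3. Applying (7) to it, we obtain
$$\Theta(\langle0,0\rangle)\equiv\pm\eta^k\pmod3.\tag{10}$$

*Every nonzero element of $\eta^k\mathbb F_3[\eta^{24}]$ is carried to $\pm\eta^k$ by some product of the operators $U$ and $V$.*

## A second investigation of the four lowest powers

**§17.** It remains to learn how often 3 divides $p_k(m)$. Let $n=24m+k$ be squarefree. Put $K=\mathbb Q(\sqrt{-3n})$ for $k=5,13$ and $K=\mathbb Q(\sqrt{-n})$ for $k=7,11$. Put $(\ell,\ell')=(3,2)$ for $k=11$, and $(2,3)$ otherwise. Then $\ell$ splits in $K$, while $K'=K\otimes\mathbb Q_{\ell'}$ is a field depending only on $k$. The units of $K$ are $\pm1$.

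Let $h$ be the class number, let $\mathfrak p$ be a prime over $\ell$, let $\nu$ be its order in the class group, and write $\mathfrak p^\nu=(\gamma)$.

Define a surjection $\psi:K'^\times/\mathbb Q_{\ell'}^\times\to\mathbb Z/3$ as follows. For $k=11$ it is the reduction of units to $\mathbb F_4^\times$. Otherwise let $\mathcal L\cong\mathbb Z_3$ be the set of 3-adic logarithms of elements of norm 1, and put $\psi(u)=\log(u/\bar u)\in\mathcal L/3\mathcal L$. In the next three paragraphs we show that
$$3\mid p_k(m)\quad\Longrightarrow\quad(h/\nu)\,\psi(\gamma)=0.\tag{11}$$

**§18.** Let $k=11$. By Gauss's formula $|S_n|=24h$, the points with $\varepsilon=1$ form $h$ orbits under $G^+$. These are permuted by $\sigma$, since $\beta=1$. By (10), $p_{11}(m)$ is congruent to $\pm\sum t_1$, summed over these orbits.

Modulo 4 these points form a single $G^+$-orbit. So the embeddings $\sqrt{-n}\mapsto v$, followed by the reduction of the Hurwitz order onto $\mathbb F_4$, all induce the same map on the integers of $K$.

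Consider a cycle of $\sigma$ of length $j$, so that $\sigma^jv=\rho(v)$ for a Hurwitz unit $\rho$. Then $g=\pi_1\cdots\pi_j\rho$ commutes with $v$, and is thus an integer of $K$ of norm $3^j$. It acts on $\xi_+$ by a unit. Hence it generates $\mathfrak p^j$, with the same choice of $\mathfrak p$ for every cycle.

Each letter reduces to 1 in $\mathbb F_4$. So $\psi(g)$ is the class of $\rho$ in the quotient of $G^+$ of order 3. Now $\rho$ is the product of the even permutations taking $(\pi_{i-1},\pi_i)$ to $(\pi_i,\pi_{i+1})$, for $1\le i\le j$. Such a permutation is a double transposition if $t_i=0$. Otherwise it is the cycle $(\pi_{i-1}\,\pi_i\,\pi_{i+1})$, and the two values of $t_i$ correspond to the two classes of 3-cycles.

Thus $\psi(g)=\pm(t_1+\dots+t_j)$ with a fixed sign. The product of all the $g$ generates $\mathfrak p^h$, and (11) follows.

**§19.** Let $k=5,7$ or $13$. Put $n'=3n$ if $k=7$, and $n'=n$ otherwise. Put $\omega=\sqrt{-3n'}\in K$, and
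$$\Sigma=\{(a,b,c):a^2+b^2+3c^2=n',\ a\equiv b\equiv c\equiv1\ (4)\},\qquad\Pi=\prod_\Sigma\frac{ab+c\omega}{ab-c\omega}.$$

We first count $\Sigma$. A maximal order of the quaternion algebra $(-1,-3)$ has class number one and twelve units. By Eichler's embedding formula (Voight, *Quaternion Algebras*, Chapter 30), the integers of $K$ embed in it in $6h$ ways if 3 ramifies, and in $12h$ ways if 3 is inert. The embeddings correspond to the solutions of
$$3a^2+3b^2+c^2=|\mathrm{disc}\,K|,\qquad b\equiv c\pmod2.$$
Here $a$ is odd and $(c+b\sqrt{-3})/2$ has odd norm. Multiplication by cube roots of unity shows that two thirds of the solutions have $b,c$ odd. Rescaling by 3 and fixing the three signs, we get $2|\Sigma|=h$ for $k=5,13$, and $2|\Sigma|=2h$ for $k=7$.

Next we factor $\Pi$. We have
$$(ab+c\omega)(ab-c\omega)=(a^2+3c^2)(b^2+3c^2),$$
which is exactly divisible by 16. At the prime $\mathfrak p$ where $\omega\equiv1\pmod4$, the number $ab+c\omega$ has valuation 1. So each factor of $\Pi$ has valuation $-2$ at $\mathfrak p$ and $2$ at $\bar{\mathfrak p}$.

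Away from 2, let $\mathfrak a(a,b,c)$ be the fractional ideal of $\mathcal O_K[1/2]$ generated by
$$b^2+3c^2,\qquad -ab-c\omega,\qquad -ac+b\omega/3.$$
Multiplying these generators by $-ab+c\omega$ gives
$$(ab-c\omega)\,\mathfrak a(a,b,c)=(b^2+3c^2)\,\overline{\mathfrak a(b,a,c)}.\tag{12}$$
For exactly one choice of sign at each point, the reflection
$$(b,c)\mapsto\pm\Big(\frac{3c-b}2,\ \frac{b+c}2\Big)\tag{13}$$
keeps the point in $\Sigma$, and this defines an involution of $\Sigma$. It fixes the first generator. It replaces the last two by the same reflection applied to their conjugates. So it replaces $\mathfrak a$ by $\bar{\mathfrak a}$.

The product of all the $\mathfrak a$ therefore equals its conjugate. By (12), so does the ideal generated by $\prod(ab-c\omega)$. Thus $\Pi$ is a unit away from 2, and
$$\Pi=\pm(\bar\gamma/\gamma)^{2|\Sigma|/\nu}.\tag{14}$$

**§20.** We now compute $\log\Pi$ factor by factor. For $w\in\mathbb Z_3$ the logarithmic series gives
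$$\log\frac{1+w\omega}{1-w\omega}\equiv2\omega(w-n'w^3)\pmod{3w\omega\mathbb Z_3}.\tag{15}$$
Taking $w=1$ shows that $\omega\in\mathcal L$ for $k=5,7$. Taking $w=3$ shows that $3\omega\in\mathcal L$ for $k=13$. On the other side, Euler's series (1) gives, modulo 3,
$$\eta\equiv\sum_{a\equiv1\,(4)}a\,x^{a^2/24},\qquad\eta^5\equiv\eta(\tau)^2\eta(3\tau),\qquad\eta^7\equiv\eta(\tau)\eta(3\tau)^2,\qquad\eta^{13}\equiv\eta(\tau)\eta(3\tau)\eta(9\tau).$$

For $k=5$, both $a$ and $b$ are prime to 3. With $w=c/(ab)$ we find
$$\log\Pi\equiv\omega\sum abc\equiv\omega\,p_5(m)\pmod{3\omega}.$$

For $k=7$, write $a=-3a'$ and $b=-3b'$; here $c$ is prime to 3. With $w=-a'b'/(cn)$, each factor is the negative of the fraction in (15). So
$$\log\Pi\equiv\omega\sum a'b'c\equiv\omega\,p_7(m)\pmod{3\omega}.$$

For $k=13$, exactly one of $a,b$ is divisible by 3. By symmetry we take $b=-3b'$ and double the sum. Let $e\in\mathbb Z_3$ be the square root of $n$ congruent to $a$, and put $\zeta=\omega/e$, so that $\zeta^2=-3$. Then
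$$(a+e)(ab+c\omega)=(b+c\zeta)\big(a(a+e)+3c^2+bc\zeta\big).$$
The involution (13) replaces $b+c\zeta$ by its conjugate times a root of unity. So the first factors contribute zero to $\log\Pi$ in total. The second factor falls under (15) with
$$w=\frac{bc}{e\,(a(a+e)+3c^2)}\equiv3ab'c\pmod9.$$
Therefore
$$\log\Pi\equiv3\omega\sum ab'c\equiv3\omega\,p_{13}(m)\pmod{9\omega}.$$

In all three cases $3\mid p_k(m)$ implies $\log\Pi\in3\mathcal L$. With (14) this proves (11).

**§21.** Divide the idele class group of $K$ by $\mathbb C^\times$, by the full local groups over $\ell$, by the units at primes not dividing 6, and by the units of $K'$ in $\ker\psi$. The quotient $\mathcal C$ lies in an exact sequence
$$\mathcal O_K[1/\ell]^\times\xrightarrow{\ \psi\ }\mathbb Z/3\longrightarrow\mathcal C\longrightarrow\mathrm{Cl}(K)/\langle\mathfrak p\rangle\longrightarrow1.$$
The first group is generated by $-1,\ell,\gamma$. So if $3\mid p_k(m)$, then (11) shows that 3 divides $|\mathcal C|$.

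Rational ideles are trivial in $\mathcal C$, so conjugation acts by inversion. Class field theory now gives a complex cubic field with quadratic resolvent $K$. In it $\ell$ splits completely, and no prime $p\ge5$ is totally ramified. Its algebra over $\mathbb Q_{\ell'}$ is either $\mathbb Q_{\ell'}\times K'$ or the one non-Galois cubic field determined by $\psi$. Different $n$ give different fields.

We count these fields by the Davenport–Heilbronn theorem, in the form given by Bhargava, Shankar and Tsimerman (arXiv:1005.0672, Theorem 8). Prescribe a set of local cubic étale algebras $R$ at each prime, containing for all large primes every algebra that is not totally ramified. The number of complex cubic fields with these completions and $|\mathrm{disc}|<X$ is then
$$\frac X4\prod_p\Big(\frac{p-1}p\sum_R\frac1{\mathrm{Disc}_p(R)\,|\mathrm{Aut}\,R|}\Big)+o(X).$$

In our case each $p\ge5$ contributes $1-p^{-2}$, and the product of these factors is $9/\pi^2$. At $\ell$ the algebra has six automorphisms. The two algebras at $\ell'$ have two and one. For each of them the field has $|\mathrm{disc}|=n\,\mathrm{Disc}_{\ell'}(R)$, so this local discriminant cancels when we count by $n$. The number of fields with $n<X$ is therefore asymptotic to
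$$\frac X4\cdot\frac12\cdot\frac23\cdot\frac16\Big(\frac12+1\Big)\frac9{\pi^2}=\frac X{48}\cdot\frac9{\pi^2}.$$
The number of squarefree $n<X$ with $n\equiv k\pmod{24}$ is asymptotic to twice this. We conclude:

*For $k=5,7,11,13$, the integers $m$ with $3\nmid p_k(m)$ have lower density at least $9/(2\pi^2)=0.4559\ldots$*

Now let $F\ne0$ lie in $\eta^k\mathbb F_3[\eta^{24}]$. By §16, $WF=\pm\eta^k$ for a product $W$ of, say, $j$ operators. By (6), the coefficient of $WF$ at $x^{n/24}$ is a combination of those of $F$ at the indices $25^a49^bn$ with $|a|,|b|\le j$. Let $\mathcal N_F(X)$ count the nonzero coefficients of $F$ with index at most $X$. Then
$$\mathcal N_{\eta^k}(X)\le(2j+1)^2\,\mathcal N_F(49^jX).$$

*Hence the nonzero coefficients of every nonzero element of $\eta^k\mathbb F_3[\eta^{24}]$ have positive lower density.*

**§22.** The multiples of 3 can be brought under this result. Put
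$$\mathsf a=\sum_{i,j\in\mathbb Z}x^{i^2+ij+j^2},\qquad\mathsf b=\frac{\eta(3\tau)^3}{\eta(\tau)},$$
so that $\mathsf a\equiv1$ and $\mathsf b\equiv\eta^8\pmod3$. The cubic identities of Borwein, Borwein and Garvan (Trans. Amer. Math. Soc. 343, 1994) give
$$\eta(\tau/3)^3=\eta\,(\mathsf a-3\mathsf b),\qquad\mathsf a(\tau/3)=\mathsf a+6\mathsf b,\qquad\eta^8=\mathsf b\,(\mathsf a^3-27\mathsf b^3).$$

Consider a series $\eta^e\Phi(\mathsf a,\mathsf b)$, with $e\ge0$ and $\Phi$ homogeneous with integer coefficients. Its part with exponents in $k/24+\mathbb Z$ consists of the monomials $\eta^e\mathsf a^i\mathsf b^j$ with $e+8j\equiv k\pmod{24}$. These reduce modulo 3 to distinct powers of $\eta$. If this part is not zero, then after division by a power of 3 it reduces to a nonzero element of $\eta^k\mathbb F_3[\eta^{24}]$. By §21 its nonzero coefficients have positive lower density.

Let $r=3u$ with $u\ge3$ odd. Then $\eta(\tau/3)^r=\eta^u(\mathsf a-3\mathsf b)^u$. If $u\equiv3,5,7\pmod8$, some $j\in\{0,1,2\}$ has $u+8j\equiv11,5,7\pmod{24}$ respectively. The corresponding monomial occurs, so the preceding remark applies.

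If $u\equiv1\pmod8$, keep the terms with $j\equiv u\pmod3$ and replace $\tau$ by $\tau/3$ once more. This gives
$$\sum_{3\mid8m+u}p_r(m)\,x^{(8m+u)/72}=\sum_{j\equiv u\,(3)}\binom uj(-3)^j\,\eta^{(u+8j)/3}(\mathsf a-3\mathsf b)^{(u-j)/3}(\mathsf a+6\mathsf b)^{u-j}.$$
By the identity for $\eta^8$, the right side again has the form $\eta^e\Phi(\mathsf a,\mathsf b)$. Its part with exponents in $11/24+\mathbb Z$ contains $p_r(m)$ for the integer $0\le m\le8$ with $8m+u\equiv33\pmod{72}$.

To see that this coefficient is not zero, use the formula of Nekrasov and Okounkov (see Han, Ann. Inst. Fourier 60, 2010):
$$p_r(m)=\sum_{\lambda\vdash m}\ \prod_{\text{hook lengths }t\text{ of }\lambda}\Big(1-\frac{r+1}{t^2}\Big).$$
All its terms have the sign $(-1)^m$ when $r+1>m^2$. This inequality holds for $r\ge75$. It also holds for $r=27$ and $r=51$, where $m=3$ and $m=2$.

**§23.** Together, §§21 and 22 prove the following.

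*Let $r\ge5$ be odd, with $r\not\equiv1,17,19,23\pmod{24}$. Then*
$$\liminf_{X\to\infty}\frac{\#\{m\le X:p_r(m)\ne0\}}X>0.$$
*If moreover $3\nmid r$, the same holds for the coefficients not divisible by 3.*

Adding the identities of Euler and Jacobi and the theorem of Serre, we obtain a classification.

*Apart possibly from exponents $r>1$ congruent to $1,17,19$ or $23$ modulo $24$, the positive powers of Euler's product that are lacunary are exactly those with*
$$r=1,\ 2,\ 3,\ 4,\ 6,\ 8,\ 10,\ 14,\ 26.$$

This settles eight of the twelve odd residue classes modulo 24, and in particular every odd exponent up to 15. The other four classes are not decided here: for them I have found no relation like (11) between the coefficients and cubic fields.
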